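# Quaquaversal Order at Positive Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tiles of a quaquaversal tiling point uniformly in all directions. Draco, Sadun and Van Wieren asked whether any form of matter is modeled on such a tiling. We show that for classical lattice gases the answer is yes. There is a translation-invariant, finite-range Hamiltonian on $\mathbb Z^3$, with finitely many spin values, such that at all low temperatures every equilibrium state carries a quaquaversal tiling. The tiling is visible in the spins, it is frozen in the pure phases, and its law is exactly isotropic. The same holds for the pinwheel tiling on $\mathbb Z^2$. Both are cases of a general theorem: in every dimension $d\ge2$, polynomial-time substitutions on growing alphabets can be enforced at positive temperature.

## 1. Introduction and Results

The quaquaversal (QQ) tiling of Conway and Radin [CR] fills $\mathbb R^3$ with copies of one triangular prism. Eight tiles form a prism twice as large, a supertile of order 1. Eight of these form a supertile of order 2, and so on. (We regard this grouping as part of the tiling.) Some of the eight are rotated, and as a result the orientations in a large supertile are nearly uniform on $SO(3)$. There is only one translation-invariant probability law $\mathfrak m$ on QQ tilings, and it is invariant under all rotations. The planar counterpart is the pinwheel tiling [R2, R3].

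Draco, Sadun and Van Wieren [DSV] measured how slowly this isotropy sets in. A spectral gap for their averaging operator follows from [BG], and Sugarman [S] proved that its spectrum is real. Here we take up their closing question, whether some form of matter is modeled on the QQ tiling. In statistical mechanics this asks for short-range forces that create QQ order and maintain it against thermal fluctuations.

Radin [R1] turned aperiodic tile sets into lattice gases with no periodic ground state. At positive temperature, van Enter, Miękisz and Zahradník [EMZ] obtained Thue–Morse order in three dimensions from an interaction of infinite range. The closest earlier result is that of Miękisz and Taati [MT], who construct non-periodic Gibbs states for a finite-range interaction in four dimensions. None of these structures has statistical rotational symmetry.

A *lattice gas* has a finite set of spin values and a Hamiltonian $H(\omega)=\sum_x e(\theta_x\omega)$. Here $(\theta_x\omega)_y=\omega_{x+y}$, and $e$ depends on finitely many spins. Its *equilibrium states* at inverse temperature $\beta$ are the translation-invariant Gibbs states. They exist, and they are exactly the invariant measures that maximize entropy minus $\beta$ times energy per site [Ge]. *Pure phases* are extremal Gibbs states.

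Scale the QQ tile by any rational factor. A *coloring* is a finite-valued, almost everywhere continuous function of the position and orientation of the tile containing the origin. It might record the approximate orientation of that tile, or whether the origin is near its center.

**Theorem 1.1.** *Fix a coloring and $\varepsilon>0$. There are a lattice gas on $\mathbb Z^3$ whose spin values are colored, a number $\beta_0$, and a measurable map $\mathcal T$ from spin configurations to QQ tilings, commuting with lattice translations, with the following properties. For every $\beta\ge\beta_0$ and every equilibrium state $\mu$:*

1. *$\mathcal T$ is defined almost surely, and its law is exactly $\mathfrak m$.*
2. *With probability at least $1-\varepsilon$, the spin at the origin has the color given by $\mathcal T$.*
3. *$\mathcal T$ is tail measurable, up to null sets. Thus almost every pure phase of $\mu$ carries one definite tiling.*

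*No pure phase is periodic. The same statements hold on $\mathbb Z^2$ for the pinwheel tiling.*

So a model with discrete spins and only lattice symmetry chooses, at random, an orientation from the full rotation group.

This is a case of a general result. Let $\mathfrak B$ be a box in $\mathbb Z^d$ with sides $Q_1,\dots,Q_d$. A *polynomial-time substitution* on $\mathfrak B$ is a sequence of maps
$$\zeta_n:\{0,1\}^{\ell(n+1)}\times\mathfrak B\to\{0,1\}^{\ell(n)},\qquad n\ge0,$$
where $\ell$ is a polynomial and one algorithm computes $\zeta_n$ in time polynomial in $n$. A *$\zeta$-hierarchy* is a nested sequence of grids, the $n$-th made of *$n$-boxes* with sides $Q_1^n,\dots,Q_d^n$, together with a letter in $\{0,1\}^{\ell(n)}$ on each $n$-box. If an $(n+1)$-box has letter $w$, its sub-box in position $u\in\mathfrak B$ must have letter $\zeta_n(w,u)$.

**Theorem 1.2.** *For each $d\ge2$ there is a box $\mathfrak B$, with all sides at least 2, with the following property. Let $\zeta$ be a polynomial-time substitution on $\mathfrak B$. Let* col *be a function of the letter and position of the $n$-box containing the origin, for some $n$. Then there are a lattice gas on $\mathbb Z^d$ with colored spins and a measurable, translation-covariant map $\mathfrak h$ from configurations to $\zeta$-hierarchies such that:*

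1. *For all large $\beta$ and every equilibrium state, $\mathfrak h$ is defined almost surely and is tail measurable up to null sets.*
2. *The spin at the origin has color $\mathrm{col}(\mathfrak h)$ with probability tending to 1 as $\beta\to\infty$, uniformly over equilibrium states.*

The slow rates found in [DSV] suggest where the difficulty lies. In a supertile of $N$ tiles, a sum over orientations can deviate from its mean by about $N^{1-1/336}$, far more than the surface area $N^{2/3}$. If the free energy of thermal defects depended on orientation at all, one would expect it to pay to break the tiling into well-chosen grains. So we make this dependence vanish identically.

Our model has two layers. The first is a *scaffold*, a tile set whose large blocks all contain each small pattern equally often. It stays ordered at low temperature. The scaffold lays out the second layer, a noisy circuit that corrects its own errors and passes the tiling down from each scale to the next. The circuit has no loops, so the data in it cannot affect the free energy.

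Several ingredients are borrowed.

- Self-simulating tile sets, the patching of holes and the sorting of errors into islands come from Durand, Romashchenko and Shen [DRS], following Gács [Ga].
- Repeated majority voting is due to von Neumann [vN], and its hierarchical form to Cirel'son [C]. The halving rule for "run" in Section 2 is Gosper's [Go].
- Noisy automata are viewed as Gibbs states in [GKLM] and [MT].
- The masking in Section 3 is in the spirit of [ISW]. Property (H3) strengthens Miękisz's strict boundary condition [M], and is a form of exact regularity [BBJS].
- Section 4 combines multiscale counting as in [FS] with Dobrushin's comparison method [D].

In Section 2 we build the circuit, and in Section 3 the scaffold. In Section 4 we show that thermal errors in the scaffold are sparse at all scales. We prove Theorem 1.2 in Section 5 and Theorem 1.1 in Section 6.

## 2. A self-correcting circuit

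Regard the last coordinate as time. Let $V=\{0,\pm e_1,\dots,\pm e_{d-1}\}$. For $s\in V$, the *$s$-predecessor* of $z$ is $z-s-e_d$. The construction involves a constant $a\ge d$, fixed below, and large integers $N$ and $p\ge10^4$, chosen in Section 3. Put
$$Q=Np,\qquad Q'=aQ,\qquad \mathfrak B=[0,Q)^{d-1}\times[0,Q').$$

Let $U$ be the set of $u\in\mathbb Z^d$ with $0\le u_\alpha<Q$ for $\alpha<d$ and $u_1+\dots+u_{d-1}\le u_d<2Q'$. It contains $\mathfrak B+Q'e_d$. For each $u\ne0$ in $U$, choose $s(u)\in V$ so that $u^-=u-s(u)-e_d$ lies in $U$.

**Words.** Let $D$ be a finite, totally ordered alphabet. It contains $0,1,\#$, all arrays $U\to\{0,1,\#\}$, and all pairs (array, bit). Let $\Theta$ be a one-dimensional cellular automaton of radius 1 on $D$. We choose $\Theta$ and the rest of $D$ in Section 5. A *$k$-word* is an element of $D^{2^k}$.

The *basic operations* on $k$-words have at most three arguments. The following ones act letter by letter:

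- the constants $0,1,\#$, the identity, $\min$, $\max$ and $\mathrm{pair}$;
- $\mathrm{start}(x)$, the array with entry $x$ at $u=0$ and $\#$ elsewhere;
- $\mathrm{merge}_s(m,m')$, the array $m$ with $m(u)$ replaced by $m'(u^-)$ whenever $s(u)=s$.

An argument of the wrong type is read as $0$ or as the array of $\#$'s. There are three more operations:

- $\mathrm{run}(x,y,z)$ is the middle third of $xyz$ after $2^k$ steps of $\Theta$;
- $\mathrm{shift}(x,y)$ is the last letter of $x$ followed by all but the last letter of $y$;
- $\mathrm{level}$ is the constant word $1^k0^{2^k-k}$.

**(2.1)** *Cut $(k+1)$-words into halves. Each half of the output of a basic operation is then a composition of basic operations on the halves of the inputs. The composition does not depend on $k$, $D$, $U$ or $\Theta$.*

This is clear for letterwise operations. For run, with halves $x_1,\dots,x_6$, put $y_i=\mathrm{run}(x_{i-1},x_i,x_{i+1})$. The output is $\mathrm{run}(y_2,y_3,y_4)\,\mathrm{run}(y_3,y_4,y_5)$. Next, $\mathrm{shift}(x_1x_2,y_1y_2)=\mathrm{shift}(x_2,y_1)\,\mathrm{shift}(y_1,y_2)$. Finally, the halves of level are $\mathrm{shift}(1,\mathrm{level})$ and $0$.

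**Gates.** A *state of order $k$* consists of $2d$ $k$-words: a *track* $x_s$ for each $s\in V$, and a *delay word* $m$. The incoming track $s$ of a cell is track $s$ of its $s$-predecessor. A *label* $t$ names, for each $s$, a basic operation and the incoming tracks to which it is applied. A label may also be *flagged*.

The gate $G_t$ computes the state of a cell from those of its predecessors. The tracks are as the label prescribes. The delay word is given, letter by letter, by
$$m_z(u)=m_{z-s(u)-e_d}(u^-)\quad(u\ne0).$$
The entry $m_z(0)$ is the incoming track 0 if $t$ is flagged, and we then say that $z$ *posts* this word. Otherwise $m_z(0)=\#$. When all gates work, $m_z(u)$ is therefore whatever was posted at $z-u$. By using start and merge, $G_t$ is a composition of basic operations.

The *idle* label is unflagged and passes each track on unchanged. The set $\Lambda$ of labels depends only on $d$. By duplicating a label we make $|\Lambda|$ odd.

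**Programs.** For each $t$ we now arrange labels on $\mathfrak B$ in a pattern $\lambda(t)$, so that gates of order $k$ compute $G_t$ at order $k+1$. All labels are idle except at the *nodes* $v_0+p\mathbf i$, where $v_0\in[0,p)^d$ is fixed. The nodes form an $N\times\dots\times N\times aN$ array. Through idle cells a word on track $s$ flies with velocity $s$ from node to node.

For $1\le j\le J$, *register $j$* is track 0 of the vertical line through $v_0+pje_1$. It continues into the box above. All boxes in a horizontal layer execute the same instruction at once. There are four kinds of instruction.

1. Copy one register to another. One node copies track 0 to track $\pm e_1$, and a later node copies it back.
2. Replace register $j$ by register $j$ of a horizontally adjacent box, in the same way. The flight takes $N$ rows of nodes.
3. Replace register $j$ by a basic operation applied to registers among $j-1,j,j+1$.
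4. Post a register.

Each instruction is allotted $2N$ rows of nodes and starts in the second. The registers are divided into five *banks*. Each bank has $4d$ *state registers*, enough for a state of order $k+1$. The program is as follows.

(i) Each bank fetches the state registers of the same bank in the adjacent boxes. It now holds its own version of the states of all predecessors.

(ii) Each bank copies all five versions to fresh registers of its own, and takes letterwise medians using min and max.

(iii) Using (2.1), each bank applies $G_{t'}$ to the medians for every $t'\in\Lambda$. It keeps the result with $t'=t$ in its state registers.

(iv) The first bank posts $\mathrm{run}(\#,\mathrm{pair}(m',\mathrm{level}),\#)$, where $m'$ is the first half of the new delay word.

Only the choice in (iii) depends on $t$. It is made by instructions that either keep register $j$ or overwrite it with register $j-1$. Beside each such node, in the unused column $J+2$, we put the label of the opposite choice. Hence:

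**(2.2)** *The number of occurrences of each label in $\lambda(t)$ does not depend on $t$.*

The number $J$ and the program depend only on $d$, and we let $a$ be twice the number of instructions. The label at node $\mathbf i$ is computable in time polynomial in $\log N$.

A *layout* is a nested sequence of grids of labeled *$k$-cells*, with sides $Q^k,\dots,Q^k,Q'^k$, in which the $k$-cells inside a $(k+1)$-cell labeled $t$ form the pattern $\lambda(t)$. Distances between cells of one order are counted in *steps*, in the maximum norm.

Suppose that each site is given an arbitrary state of order 0. Define the state of a $(k+1)$-cell as the letterwise median, over the five banks, of the state registers in its top layer. A cell is *faulty* if its state is not the one that its gate computes from its predecessors.

**Lemma 2.3.** *Let $y$ be a $(k+1)$-cell. Suppose that the faulty $k$-cells inside the $(k+1)$-cells within two steps of $y$ fit in a cube of side 250 steps. Then $y$ is not faulty.*

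*Proof.* If there is no fault in the layer of $y$, every bank applies the right gate to the medians, which are by definition the states of the predecessors.

Otherwise the programs of the predecessors ran without faults, so each ended with five identical banks. Since $p\ge10^4$, the cube meets at most one register, and only flights bound for a single register. Delay words of order $k$ never affect tracks. So at most two of the five bank numbers are damaged. Each undamaged bank receives at least three correct versions in (ii), finds the correct medians, and ends with the correct state. The median of the five results is therefore correct. ∎

## 3. The scaffold

A *rule system* is a finite alphabet together with sets $R_1,\dots,R_d$ of pairs allowed at sites $z,z+e_\alpha$. A pattern is *legal* if all its adjacent pairs are allowed. A legal configuration on $\mathbb Z^d$ is *perfect*. A site $z$ is an *error* of $\sigma$ if $(\sigma_z,\sigma_{z+e_\alpha})\notin R_\alpha$ for some $\alpha$, and $E(\sigma)$ is the set of errors.

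We use a metric adapted to $\mathfrak B$. Let $Q'^{\gamma}=Q$, so that $\frac12\le\gamma<1$, and put
$$|x|=\max(|x_1|,\dots,|x_{d-1}|,|x_d|^\gamma).$$
Closed balls are written $B(x,r)$, and $B(r)=B(0,r)$. For $r\ge1$ they have $O(r^{d+1})$ points. A $k$-cell has diameter at most $Q^k$. For $c\ge1$, the $k$-cells meeting $B(x,cQ^k)$ are within $c^2+1$ steps of the cell of $x$. A function has *range $r$* if it depends only on the symbols in $B(r)$.

**Theorem 3.1.** *For suitable $N$, $p$ and $v_0$ there is a rule system $X$ with labeled symbols that has perfect configurations. Each perfect configuration determines a layout whose 0-cells have the labels of its symbols. Each order of this layout is given by a local, translation-covariant rule. Moreover, there is $K\ge2$ such that for all $r\ge1$:*

**(H1)** *If all errors in $B(10Kr)$ lie in $B(r)$, they can be removed by a change inside $B(Kr)$ that creates no new errors.*

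**(H2)** *Configurations with no error in $B(Kr)$ show at most $Kr^{d+1}$ patterns on $B(r)$.*

**(H3)** *Let $f$ have range $r$, with $|f|\le1$. There are a constant $\bar f$ and a function $\psi$ of range $Kr$ such that $|\psi|\le K$, $\psi=0$ when there is no error in $B(Kr)$, and $f$ and $\bar f+\psi$ have the same sum over a period of any periodic configuration.*

We say that one rule system *simulates* another if the following hold. Its symbols carry addresses modulo a box, which must increase by $e_\alpha$ in direction $\alpha$, so that legal patterns on connected sets split into blocks. Each legal block decodes to a symbol of the second system, and blocks that are legal side by side decode to an allowed pair. There is an encoding, in which a block depends on the symbols within one step, that takes legal patterns on boxes to legal patterns. Finally, these maps are inverse bijections between perfect configurations, when the origin is given address 0.

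Write all symbols as strings over $\Lambda$, with the label as first letter. Ill-formed strings belong to no allowed pair. Starting from any labeled system $X$ we build three systems $Y$, $C$, $W$. We then choose $X$ so that it simulates its own $W$.

**Overlapping.** A symbol of $Y$ is a $3\times\dots\times3$ array of symbols of $X$, with the label of its center. Two neighbors are allowed if both arrays are legal and they agree where they overlap. Perfect configurations of $Y$ and $X$ correspond bijectively.

**Masking.** Identify the symbols of $Y$ with $\mathbb Z/q$, where $q$ is a power of $|\Lambda|$ and the label of $u$ is $u \bmod|\Lambda|$. Note that $q$ is odd. Put $N=7q$. A block of $C$ has sides $N,\dots,N,aN$. We cut it into cubes of side $q$, indexed by $\mathbf b\in(\mathbb Z/7)^{d-1}\times\mathbb Z/7a$. For a position $(i_1,\dots,i_d)$ in a cube, put $\varphi=i_1+i_2$ and $\varphi'=i_1-i_2$, modulo $q$.

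The cubes $je_\alpha$ with $|j|\le2$ join up into *stars*, one around each cube $\mathbf b=0$. The cubes $je_\alpha$ with $j\ne0,\pm1$ join up into *bars*. Each bar overlaps two neighboring stars, in the cubes $\pm2e_\alpha$.

A site has *public* variables $\mathbf b,i_1,\dots,i_d,\tau,\chi,\chi'$. It has *private* variables $h,h'\in\mathbb Z/q\cup\{*\}$ and bits $\bar h,\bar h'$. The constraints are these.

1. Addresses increase correctly, and $\tau\in\Lambda$ is constant on a block.
2. The address and $\tau$ determine $\chi$ and $\chi'$, as follows.
   - In cube $2e_\alpha$, the bit $\chi$ says whether $\varphi'=\varphi$. In cubes $e_\alpha$ and $3e_\alpha$ it says the opposite.
   - In cube $-2e_\alpha$ it says whether $(\varphi',\varphi)$ is allowed by $Y$ in direction $\alpha$. In cubes $-e_\alpha$ and $-3e_\alpha$ it says the opposite.
   - Elsewhere $\chi=0$.
   - In cube 0, $\chi'=\tau-\varphi\bmod|\Lambda|$. Elsewhere $\chi'=*$.
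3. $h\ne*$ exactly on stars, and $h'\neq *$ exactly on bars.
4. If $h\ne*$ at both $z$ and $z+e_\alpha$, then $h(z+e_\alpha)=h(z)-\varphi(e_\alpha)$. A separate constraint says the same of $h'$ and $\varphi'$.
5. $\bar h=1$ exactly when $h=0$, and $\bar h'=1$ exactly when $h'=0$.
6. If $\chi'\ne*$, then $h\equiv\chi'\pmod{|\Lambda|}$.
7. $(\bar h,\bar h',\chi)\ne(1,1,0)$.

On a star, $h=u-\varphi$ for a constant $u$. This is the decoded symbol, and by constraint 6 its label is $\tau$. On a bar, $h'=u'-\varphi'$. In a cube where they overlap, $\bar h=\bar h'=1$ exactly where $(\varphi,\varphi')=(u,u')$. So constraint 7 says that a bar copies the symbol of one star and checks it against the next. Thus $C$ simulates $Y$.

A *view* at a site is either a pair of its variables, or the list of variables in one constraint involving the site.

**Lemma 3.2.** *In a perfect configuration of $C$, the number of sites in a block at which a given view takes given values depends only on the labels $\tau$ of that block and its neighbors.*

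*Proof.* This is clear for public views. In a cube where it is present, $h$ is equidistributed on every slice $i_\alpha=\text{const}$, whatever $u$ is. So is $h'$. Where both are present, $(h,h')$ is equidistributed on the cube, since $q$ is odd. Where $\chi'$ is present, it is a function of $h$, and $h'=*$. This settles constraints 3–6 and all pairs not involving $\chi$.

The cubes $e_\alpha$ and $2e_\alpha$ carry the same $h$ and opposite $\chi$. Together they show each value of $h$ with each value of $\chi$ exactly $q^{d-1}$ times. The same holds for $-e_\alpha$ and $-2e_\alpha$. For $h'$, pair $\pm2e_\alpha$ with $\pm3e_\alpha$. In the other cubes where these variables are present, $\chi=0$. This settles all pairs.

Finally, the joint counts of three bits are determined by the counts of the pairs and of any one triple, and $(1,1,0)$ does not occur. ∎

**Drawing.** Give each site of $C$ a unit cube. For each constraint choose a separate point in the interior of the cube or, if it involves two sites, inside their common face. For each variable draw a polygonal tree joining the points of its constraints. The tree otherwise stays in the interior of its cube and avoids the other chosen points. Do this periodically and in general position, so that no other point lies on three trees.

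Now cut each unit cube into $\kappa^d$ small cubes, the sites of $W$. A symbol of $W$ consists of an address modulo $\kappa$ and a value for each variable whose tree meets the closed small cube. Neighbors must agree on shared variables. Each constraint is imposed at one small cube containing its point. Then $W$ simulates $C$. For a large $\kappa$, depending only on $d$, compactness gives:

**(3.3)** *A window of radius two steps, centered in the block of a site $z$, shows only variables from a single view at $z$.*

The small cube of constraint 2 knows $\tau$ and the address $\mathbf i$ of $z$. Give it the label that $\lambda(\tau)$ has at node $\mathbf i$. All other symbols of $W$ are idle.

**Closing the loop.** We use the fixed-point construction of [DRS, §2]. Given the description $\pi$ of a deterministic Turing machine and a large integer $P$, define a rule system $X(\pi,P)$ as follows. A symbol has an address modulo $P$ and a bounded number of other fields, blank where unused. In each block, a square of side $\lfloor P/2\rfloor$ holds the space-time diagram of an accepting run of $\pi$ on an input
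$$(\pi,P,w,w_1,\dots,w_d).$$
Here $w,w_1,\dots,w_d$ are strings of a length $l$ specified below. Chains of sites holding equal letters force $w_\alpha$ to equal the string $w$ of the next block in direction $\alpha$. The site of the input row holding the first letter of $w$ has that letter as its label. All other sites are idle.

Symbols of $X(\pi,P)$ have length $O(|\pi|+\log P)$, regardless of $l$. So do those of the system $W(\pi,P)$ built from it, and we let $l$ be their length. Each step above is explicit, so the allowed pairs of $W(\pi,P)$ can be recognized in time polynomial in $|\pi|+\log P$.

Let $\pi_0$ be the machine that, on input $(\pi,P,w,w_1,\dots,w_d)$, checks that each $(w,w_\alpha)$ is allowed by $W(\pi,P)$ in direction $\alpha$. For large $P$ its runs with $\pi=\pi_0$ fit in the square. Then $X=X(\pi_0,P)$ simulates its own $W$. Fix such a $P\ge10^4$, large enough that $N>J+a+2$, and put $p=\kappa P$.

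Composing the encodings gives a map $\Gamma$ from perfect configurations of $X$ to themselves. It replaces the symbol at $z$ by a copy of $\mathfrak B$, whose contents depend on the symbols within three steps of $z$. If $z$ has label $t$, the labels in this copy form $\lambda(t)$. Every perfect configuration is uniquely $\theta_v\Gamma(g)$ with $v\in\mathfrak B$, and $v$ and $g$ are found locally. Iterating gives the layout.

The unused part of a block contains a legal cube of side 10, and encoding turns any legal cube of side at least 10 into a larger one. By compactness, perfect configurations exist.

**Lemma 3.4.** *There are $K_0,K_1$ such that for $r\ge1$, a pattern legal on $B(K_1r)\setminus B(r)$ agrees with a perfect configuration on $B(2K_0r)\setminus B(K_0r)$. A pattern legal on all of $B(K_1r)$ agrees with one on $B(2K_0r)$.*

*Proof.* Let $k\ge1$ be least with $Q^k\ge2r$. A box with a small box removed from deep inside it is connected. So a legal pattern there has consistent addresses and can be decoded, and its complete blocks form a region of the same kind. In this way we get legal patterns $\sigma_0=\sigma,\sigma_1,\dots,\sigma_k$ of $X$ on the cells of orders $0,\dots,k$ contained in the region.

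The hole lies in a $2\times\dots\times2$ cube of $k$-cells, which we discard. The pattern $\sigma_k$ came from a legal pattern of $Y$, whose arrays reach into this cube. The cells outside the cube whose arrays cover a given cell form a nonempty connected set, so they all give it the same symbol. Each adjacent pair is covered by one of these arrays. Hence $\sigma_k$ extends legally across the cube.

Given $n$, compactness shows that for large $K_1$ this extension agrees with a perfect $g_k$ within $n$ steps of the cube. Put $g_i=\Gamma^{k-i}(g_k)$, aligned with the cells.

By compactness again, there is $c\ge3$ such that a pattern legal on the 1-cells within $c$ steps of a given 1-cell coincides, on that cell, with $\Gamma$ of its decoding. So if $g_{i+1}=\sigma_{i+1}$ within $c$ steps of a cell, then $g_i=\sigma_i$ inside it. Descending, $g_0=\sigma$ at $x$ whenever $g_k=\sigma_k$ on all $k$-cells meeting $B(x,2(c+1)Q^k)$. Since $2r\le Q^k\le2Qr$, it remains to choose $K_0$, then $n$, then $K_1$. If there is no hole, nothing is discarded. ∎

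*Proof of Theorem 3.1.* For (H1), replace the pattern on $B(2K_0r)$ by the perfect one from Lemma 3.4.

For (H2), the lemma reduces us to perfect configurations. Write one as $\theta_v\Gamma^k(g)$, with $k$ least such that $Q^k\ge r$. Its pattern on $B(r)$ is determined by $v$, for which there are $O(r^{d+1})$ choices, and by boundedly many symbols of $g$.

For (H3), define on perfect configurations
$$Sf(g)=\sum_{u\in\mathfrak B}f(\theta_u\Gamma g).$$
In each direction, $S$ divides the radius of dependence by the side of $\mathfrak B$ and adds at most 4. So if $i$ is least with $Q^i\ge r$, then $S^if$ depends on the symbols within nine steps. The sum of such a function over a block of side $P$ depends on a window of $W$ of radius two. By (3.3) and Lemma 3.2, $S^{i+1}f$ depends only on the labels within one step. Nodes are far from each other and from the boundary of $\mathfrak B$, so (2.2) shows that $S^{i+2}f$ is constant.

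Thus, with $k=i+2$, the average of $f$ over any $k$-cell of any perfect configuration is one constant $\bar f$. The $k$-cell containing 0 is determined by the pattern on $B(c'r)$, for a constant $c'$. Put $T_y(\sigma)=|\mathfrak B|^{-k}f(\sigma)$ if $\sigma$ agrees on $B(c'r)$ with a perfect configuration in which $0$ and $y$ share a $k$-cell. Otherwise put $T_y(\sigma)=0$. Let
$$\psi=f-\bar f-\sum_y\,(T_y-T_y\circ\theta_{-y}).$$
The last term sums to zero over any period. The function $\psi$ is bounded by $2+2^{d+1}$, has range $O(r)$, and vanishes on perfect configurations. Lemma 3.4 now gives (H3). ∎

We may add to each symbol a variable $\xi$ from any finite set containing 0, and count $\xi_z\ne0$ as an error. Properties (H1)–(H3) persist with a larger $K$. For (H3), note that $f(\sigma,\xi)-f(\sigma,0)$ vanishes away from errors.

## 4. The scaffold at positive temperature

In this section we take a rule system that has perfect configurations and satisfies (H1)–(H3), and we let the energy be the number of errors. Fix $M=Q^{2b}$ with $Q^b\ge100KQ$, and put $L_j=M^j$. Constants $C$ do not depend on $j$ or $\beta$.

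A *$j$-island* of a set $E$ is a nonempty subset of diameter at most $L_j$, at distance more than $L_{j+1}/10$ from the rest of $E$. Distinct $j$-islands are more than $L_{j+1}/10$ apart. The *anchor* of an island is its lexicographically first site.

**(4.1)** *If $E$ has no $i$-island for $i<j$, then every $x\in E$ has at least $2^j$ points of $E$ within distance $L_j/4$.*

Indeed, $E\cap B(x,L_i/2)$ is not an $i$-island, so some $y\in E$ has $L_i/2<|x-y|\le L_i/2+L_{i+1}/10$. The balls of radius $L_i/4$ about $x$ and $y$ are disjoint and lie in $B(x,L_{i+1}/4)$. Now use induction.

Let $\Omega_j$ be the set of configurations whose errors have no $i$-island for $i<j$. We *repair* a $j$-island anchored at $x$ by changing $B(x,KL_j)$ as in (H1), following a fixed local rule. Repairing all $j$-islands at once maps $\Omega_j$ into $\Omega_{j+1}$, because an island of order at most $j$ in the result would have been one before. Let $\pi_j:\Omega_0\to\Omega_j$ be the composition of the first $j$ of these maps. It is local and commutes with translations.

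**Theorem 4.2.** *For all large $\beta$, every equilibrium state $\mu$ and every $j\ge0$,*
$$\mu\{0\in E(\pi_j\sigma)\}\le C\exp\left(-\tfrac14\beta^{1/4}2^{j/2}\right).$$

We work on a torus $\mathbb T$ shaped like a cell of very high order. We first count configurations.

**Lemma 4.3.** *(a) Consider configurations with a $j$-island of $n$ errors, anchored at $x$ and containing no island of lower order. They show at most $e^{Cn}$ patterns on $B(x,KL_j)$.*

*(b) For any $n_*\ge1$, the number of configurations in $\Omega_j$ with $n$ errors is at most*
$$|\mathbb T|^C\exp\left(C(1+n_*^22^{-j})\,n+C2^{-n_*/2}|\mathbb T|\right).$$

*Proof.* Take a box shaped like an $m$-cell and subdivide it repeatedly. Call a sub-box of order $i$ *dirty* if there is an error within $KQ^i$ of its corner. Describe a box by saying whether it is dirty. If it is not, name its pattern, which takes $C(i+1)$ bits by (H2). If it is, describe its sub-boxes, or its symbol when $i=0$. With $n_i$ dirty boxes of order $i$, the description has at most
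$$C(m+1)+C\sum_i(i+1)n_i$$
bits.

Put $l=\min(j,\lfloor i/2b\rfloor)$. By (4.1), a dirty box of order $i$ has $2^l$ errors within $(K+1)Q^i$ of its corner. Each error is this close to boundedly many corners. So $n_i\le C2^{-l}n$.

For (a), enclose $B(x,KL_j)$ in a box with $Q^m\le3QKL_j$. Only errors of the island can make its sub-boxes dirty, and $m+1\le C(j+1)\le Cn$ by (4.1). So the description has at most $Cn$ bits. For (b), use the bound above for $i\le n_*$, and $n_i\le2^{-i}|\mathbb T|$ for $i>n_*$. ∎

For a function $f$ of configurations on $\mathbb T$, let $\|f\|_L$ be the least $c$ such that $|f|\le c$, and $|f(\sigma)-f(\sigma')|\le ce^{-r/L}$ whenever $\sigma=\sigma'$ on $B(r)$. Write $\Sigma f(\sigma)=\sum_xf(\theta_x\sigma)$.

**Lemma 4.4.** *Suppose $L\ge1$ and $\|f\|_L\le1$.*

*(a) There is a constant $A$ with $|\Sigma f(\sigma)-A|\le CL^{d+2}|E(\sigma)|$ for all $\sigma$.*

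*(b) Let $\sigma$ have no error in $B(x,3KL_j)$. Let $\tau=\sigma$ outside $B(x,KL_j)$, and let $E(\tau)=E(\sigma)\sqcup I$ with $I\ne\emptyset$. Then $|\Sigma f(\tau)-\Sigma f(\sigma)|\le CL^{d+2}|I|$.*

*Proof.* By freezing the symbols outside successive balls, write $f=\sum_{r\ge1}f_r$, where $f_r$ has range $r$ and $|f_r|\le Ce^{-r/L}$. Use (H3) to replace each $f_r$ by a constant plus $\psi_r$.

In (a), $\psi_r$ is nonzero at no more than $Cr^{d+1}|E(\sigma)|$ sites. In (b), only sites within $Kr+KL_j$ of $x$ contribute. If $r>L_j$, there are at most $Cr^{d+1}$ of them. If $r\le L_j$, then $\psi_r$ vanishes at all of them for $\sigma$, and at all but $Cr^{d+1}|I|$ of them for $\tau$. Sum over $r$. ∎

We now sum out the islands, one order at a time.

**Lemma 4.5.** *For large $\beta$ there are functions $\phi_i$ with $\|\phi_i\|_{L_{i+1}}\le e^{-\beta2^i/4}$ such that, for $\sigma\in\Omega_j$,*
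$$\sum_{\pi_j\tau=\sigma}e^{-\beta|E(\tau)|}=e^{-H_j(\sigma)},\qquad H_j=\beta|E|+\sum_{i<j}\Sigma\phi_i .$$

*Proof.* The case $j=0$ is trivial. Assume the lemma for $j$. For large $\beta$ we have $\|\sum_{i<j}\phi_i\|_{L_j}\le1$, and the coefficients $CL_{i+1}^{d+2}\|\phi_i\|_{L_{i+1}}$ from Lemma 4.4 add up to at most 1.

Let $\sigma$ be any configuration. An *excitation* at $x$ is a pattern on $B(x,KL_j)$ together with a set $I$, subject to three conditions:

- inserting the pattern in $\sigma$ adds exactly the errors $I$ and removes none;
- $I$ is then a $j$-island anchored at $x$, and contains no island of lower order;
- repairing $I$ restores $\sigma$.

A family of excitations is *compatible* if its islands are more than $L_{j+1}/10$ apart. For $\sigma\in\Omega_{j+1}$, the configurations in $\Omega_j$ that are repaired to $\sigma$ are exactly those obtained by inserting a compatible family. To see that insertion creates no other island of order at most $j$, note that such an island would lie entirely in $E(\sigma)$ or in one $I$.

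For $0<t\le1$, let $\mathbb P_{\sigma,t}$ give a compatible family $\eta$ probability proportional to $t^{|\eta|}\exp(H_j(\sigma)-H_j(\sigma^\eta))$. Here $|\eta|$ is the number of excitations and $\sigma^\eta$ is the result of inserting them. Write $\eta_x$ for the excitation at $x$, possibly none. Define
$$\phi_j(\sigma)=-\int_0^1\mathbb P_{\sigma,t}\{\eta_0\ne\text{none}\}\,\frac{dt}t .$$
Differentiating in $t$ shows that $-\Sigma\phi_j$ is the logarithm of the total weight at $t=1$. This gives the formula for $j+1$, and it remains to bound $\phi_j$.

Condition on all excitations other than $\eta_x$. By Lemma 4.4(b), an excitation at $x$ with $n$ errors has relative weight at most $te^{-(\beta-1)n}$. By (4.1), $n\ge2^j$. By Lemma 4.3(a), these bounds add up to at most $tz_j$, where $z_j=e^{-\beta2^j/2}$. In particular $|\phi_j|\le z_j$.

Now compare the conditional laws at $x$ for two pairs $(\sigma,\eta)$ and $(\sigma',\eta')$. Let $s$ be the distance from $x$ to their nearest disagreement, ignoring $\eta_x$. If $s>L_{j+1}$, the same excitations are available, and the two backgrounds agree on $B(x,2s/3)$. Split the sums in $H_j$ into sites within $s/3$ of $x$ and the rest. Near terms barely distinguish the backgrounds, and far terms barely see the insertion. So the two energies of an insertion differ by at most
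$$Cs^{d+1}e^{-s/3L_j}+C\sum_{|y|>s/3}e^{-|y|/L_j}\le CL_j^{d+1}e^{-s/4L_j}.$$
The conditional laws are therefore within total variation distance
$$t\epsilon\, e^{-s/4L_j},\qquad \epsilon=CL_j^{d+1}z_j .$$
With a larger $C$ this also holds for $s\le L_{j+1}$, where the distance is at most $tz_j$.

Suppose $\sigma=\sigma'$ on $B(r)$. Repeatedly resample both families at one random site, coupling the conditional laws optimally. Each chain alone is irreducible, so a stationary law of the pair couples $\mathbb P_{\sigma,t}$ with $\mathbb P_{\sigma',t}$. Its disagreement probabilities satisfy
$$p_x\le t\epsilon\Big(e^{-(r-|x|)_+/4L_j}+\sum_ye^{-|x-y|/4L_j}p_y\Big).$$
Put $p_*=\max_xp_xe^{(r-|x|)_+/L_{j+1}}$. Since $L_{j+1}\ge8L_j$, we get $p_*\le t\epsilon(1+CL_j^{d+1}p_*)$. So $p_*\le2t\epsilon$ for large $\beta$, uniformly in $j$. Hence
$$|\phi_j(\sigma)-\phi_j(\sigma')|\le2\epsilon e^{-r/L_{j+1}},$$
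and $2\epsilon\le e^{-\beta2^j/4}$. ∎

*Proof of Theorem 4.2.* By Lemma 4.4(a), $\big|H_j-A-\beta|E|\big|\le|E|$ for a constant $A$. Wrap a perfect pattern around $\mathbb T$ and apply $\pi_j$. The result has $o(|\mathbb T|)$ errors, so
$$\sum_\tau e^{-\beta|E(\tau)|}\ge e^{-A-o(|\mathbb T|)}.$$
On the other hand, take $n_*=\beta^{1/4}2^{j/2}$ in Lemma 4.3(b). The coefficient of $n$ there is at most $C\sqrt\beta$, so
$$\sum_\tau e^{-\beta|E(\tau)|+\frac\beta2|E(\pi_j\tau)|}\le e^{-A}\sum_{\sigma\in\Omega_j}e^{-\frac\beta4|E(\sigma)|}\le e^{-A}\,|\mathbb T|^C\,e^{C2^{-n_*/2}|\mathbb T|}.$$

Let the torus grow. Adding the local term $\frac\beta2\mathbf 1\{0\in E(\pi_j\sigma)\}$ raises the pressure by at most $C2^{-n_*/2}$. By the variational principle, it raises it by at least $\frac\beta2\mu\{0\in E(\pi_j\sigma)\}$. ∎

## 5. The Hamiltonian

We now prove Theorem 1.2.

**The automaton.** Choose $\Theta$ to imitate the following Turing machine, started at the left end of the word $\mathrm{pair}(m',\mathrm{level})$. The machine reads $k$ and puts $n=k+1$. In the first array of $m'$ it finds a $u\in\mathfrak B$ whose entry $u+Q'e_d$ is not $\#$, taking $u=0$ if there is none. It reads this entry in the first $\ell(n+1)$ arrays as a binary word $w$. It then writes $\zeta_n(w,u)$ at the left end and halts. This takes time polynomial in $n$, which is less than $2^k$ for all $n\ge n_0$.

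The *letter* $w(y)$ of an $n$-cell $y$ consists of the first $\ell(n)$ letters of the entry $m(0)$ at its flagged $(n-1)$-cell.

**The grids.** The *children* of an $(n+1)$-cell are the $n$-cells at offsets $u+Q'e_d$, $u\in\mathfrak B$, from its flagged cell. Every cell has exactly one parent. The sets of sites descended from the $n$-cells form nested grids, and these will be the $n$-boxes.

Let $y_n$ be the ancestor of order $n$ of the origin, and $u_n$ its position among the children of $y_{n+1}$. Then $y_n\subset B(10Q^n)$, and the height of its flagged cell tends to $-\infty$. Step (iv) of the program and the rule for delay words give:

**(5.1)** *Let $n\ge n_0$. If no faulty $k$-cell meets $B(Q^{k+3})$ for any $k\ge n-1$, then $w(y_n)=\zeta_n(w(y_{n+1}),u_n)$.*

We may assume that col refers to an order $n\ge n_0$. Let $\sigma$ be a configuration of $X$, and let $\eta$ assign a state of order 0 to each site. For a suitable $R$, if $\sigma$ agrees with a perfect configuration on $B(R)$, then the position and letter of $y_n$ can be read from $(\sigma,\eta)$ on $B(R)$. Let $\mathrm{col}^*(\sigma,\eta)$ be the resulting color. When this reading fails, let it be a fixed color.

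**The energy.** A spin is a triple $\omega_z=(\sigma_z,\eta_z,c_z)$, where $c_z$ is its color. Identify the set of states and the set of colors with cyclic groups, and define the *noise*
$$\xi_z=\Big(\eta_z-G_{\mathrm{label}(\sigma_z)}(\eta\text{ at the predecessors of }z),\ \ c_z-\mathrm{col}^*(\theta_z\sigma,\theta_z\eta)\Big).$$
The Hamiltonian counts the sites $z$ at which $\xi_z\ne0$ or $\sigma$ has an error. It is translation invariant, has finite range, and does not depend on $\beta$.

**Lemma 5.2.** *In every equilibrium state of this Hamiltonian, the law of $(\sigma,\xi)$ is an equilibrium state of the model of Section 4, for the system $X$ with the added variable $\xi$.*

*Proof.* The map $\omega\mapsto(\sigma,\xi)$ is local and preserves energy. Given $(\sigma,\xi)$, we can solve for $\eta$ one layer at a time, and then for $c$. By compactness the map is onto, and by averaging every invariant measure has an invariant preimage.

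Likewise, $\omega$ on a cube is determined by $(\sigma,\xi)$ on the cube and $\omega$ on a boundary layer of fixed thickness. So the map preserves the entropy per site of every invariant measure. It therefore takes maximizers to maximizers. ∎

Apply the maps $\pi_j$ to $(\sigma,\xi)$. Let $\mathcal G_j$ be the event that, for every $i\ge j$, the configuration $\pi_i(\sigma,\xi)$ has no error in $B(R+L_{i+2})$. Theorem 4.2 and a union bound give

**(5.3)** *$\mu(\mathcal G_j)\to1$ as $j\to\infty$. Also $\mu(\mathcal G_0)\to1$ as $\beta\to\infty$, uniformly in $\mu$.*

So almost surely each site is changed only finitely often, and $\pi_j(\sigma,\xi)$ converges to $(g,0)$ with $g$ perfect. From now on, cells, labels, states and faults refer to $\eta$ and the layout of $g$.

Let $Z_j$ be the union of the balls $B(x,KL_i)$ over all repaired $i$-islands with $i\ge j$. Put $k_0=0$ and $k_j=(2j-1)b$ for $j\ge1$.

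**Lemma 5.4.** *If $k\ge k_j$, every faulty $k$-cell is within distance $10Q^k$ of $Z_j$.*

*Proof.* Outside $Z_0$ we have $(\sigma,\xi)=(g,0)$, so no site there is faulty. This is the case $j=k=0$. By Lemma 2.3, a faulty $(k+1)$-cell has a faulty $k$-cell inside a cell at most two steps away. Since $3Q^{k+1}+10Q^k\le4Q^{k+1}$, the claim passes from $k$ to $k+1$.

To pass from $j$ to $j+1$, let $k+1=k_{j+1}$, so that $Q^{k+1}=Q^bL_j$. Let $y$ be a $(k+1)$-cell farther than $10Q^{k+1}$ from $Z_{j+1}$. Each faulty $k$-cell near $y$ is then within $10Q^k$ of the ball of a $j$-island. These balls have radius $KL_j\le Q^k$, and their centers are more than $L_{j+1}/10>10Q^{k+1}$ apart. So only one ball is involved, and the faults lie within $11^2+1$ steps of its center. By Lemma 2.3, $y$ is not faulty. ∎

On $\mathcal G_j$, for $i\ge j$, the set $Z_i$ is farther than $R+L_{i+2}/2$ from the origin. For $k_i\le k<k_{i+1}$ this exceeds $Q^{k+3}+11Q^k$. Hence no faulty $k$-cell meets $B(Q^{k+3})$ for any $k\ge k_j$.

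By (5.1) and (5.3), the letters of the ancestors of the origin almost surely obey the substitution from some order on. By translation invariance the same is true for every site. Give each box the letter obtained by substituting down from any sufficiently high ancestor. This defines the hierarchy $\mathfrak h(\omega)$, by a covariant rule that does not involve $\beta$ or $\mu$.

On $\mathcal G_0$ we have $(\sigma,\xi)=(g,0)$ on $B(R)$, and the substitution is obeyed from order $n_0$ on. So $c_0=\mathrm{col}(\mathfrak h)$ there, and (5.3) gives statement 2.

Finally, the position of the grid of $n$-cells is invariant under a nonzero translation. It is therefore tail measurable up to null sets: approximate it by local functions and translate these far away. Given the grids, $w(y_n)$ is read from spins whose height tends to $-\infty$, and $\mathfrak h$ is determined by such letters for arbitrarily large $n$. So $\mathfrak h$ is tail measurable. This proves Theorem 1.2. ∎

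## 6. The quaquaversal tiling

We treat both tilings together. Let $\Delta$ be the tile, with a vertex at the origin. Let $\rho$ be the expansion factor, 2 or $\sqrt5$, and $\mathcal O$ the group of orientations, $SO(3)$ or $O(2)$. A supertile of order $m$ is $O(\rho^m\Delta)+v$, with $O\in\mathcal O$. The formulas giving $(O,v)$ for its daughters have coefficients in a fixed quadratic field.

We use one known fact [CR, R3]: the orientation of a uniformly chosen tile in a supertile of order $m$ tends in law to Haar measure on $\mathcal O$ as $m\to\infty$. By equicontinuity, this convergence is uniform in the orientation of the supertile.

**Lemma 6.1.** *Every $\mathbb Z^d$-invariant law on tilings, grouped into supertiles of all orders, equals $\mathfrak m$.*

*Proof.* First take an $\mathbb R^d$-invariant law. Given the orientation of the supertile of order $m$ containing the origin, the origin is uniformly distributed in it. Letting $m\to\infty$, the supertile of any fixed order containing the origin has Haar-distributed orientation. These supertiles exhaust space almost surely, so the law is unique. This law is $\mathfrak m$, which is thus ergodic and rotation invariant.

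The eigenvalues of the translation action form a countable, rotation-invariant subset of $\mathbb R^d$, so only 0 occurs. The $\mathbb Z^d$-invariant functions are spanned by eigenfunctions, so $\mathbb Z^d$ acts ergodically. If $\nu$ is any $\mathbb Z^d$-invariant law, the average of its translates by $[0,1)^d$ is $\mathfrak m$. Since ergodic measures are extremal, almost all these translates equal $\mathfrak m$. Hence $\nu=\mathfrak m$. ∎

We now write the tiling as a substitution on $\mathfrak B$. Regard $n$-boxes as solid boxes in $\mathbb R^d$, each with coordinates based at its corner. Fix $c$ so that a supertile of order $m_n=c(n+1)$ can contain an $n$-box, for all $n$. Fix $r_0$ so that any such supertile meeting the box has $\|v\|\le r_0\rho^{m_n}$. Let $J'$ bound the number of non-overlapping ones with $\|v\|\le(r_0+2)\rho^{m_n}$. By scaling, $r_0$ and $J'$ do not depend on $n$. Put $\delta_n=2^{-(n+n_1)^3}$, with $n_1$ large.

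A *valid* letter of order $n$ is a list of at most $J'$ pairs (matrix, vector), with entries in $\delta_n\mathbb Z$ and vectors of length at most $(r_0+2)\rho^{m_n}$, that has a *witness*. A witness is a list of true pairs $(O,v)$, within $\delta_n$ of the listed ones in each entry, whose supertiles of order $m_n$ have disjoint interiors and cover the $n$-box.

Letters have $O(n^3)$ bits. The existence of a witness is a first-order statement in boundedly many real variables. By Tarski's quantifier elimination it is a fixed combination of polynomial inequalities in the listed numbers and in $\delta_n,\rho^{m_n},Q^n,Q'^n$. So it can be tested in polynomial time.

Define $\zeta_n(w,u)$ as follows.

1. If $w$ is not valid, replace it by a standard valid letter, describing one supertile that contains the box.
2. Apply the subdivision formulas $c$ times to each listed pair, and move the origin to the corner of sub-box $u$.
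3. Keep the pairs with $\|v\|\le(r_0+1)\rho^{m_n}$, and round their entries to the nearest multiple of $\delta_n$.

Before rounding, the pairs are within $C^{n+1}\delta_{n+1}\le\delta_n/2$ of the true descendants of a witness. Those kept number at most $J'$ and include all that meet the sub-box. So the output is valid, and inherits a witness. This is a polynomial-time substitution, and every letter in a $\zeta$-hierarchy is valid.

*Proof of Theorem 1.1.* Under an invariant law on hierarchies, the origin is uniformly placed in its $n$-box. So these boxes exhaust space almost surely. Choose a witness for the letter of each. It differs from the witness inherited from the next box by at most $2\delta_n$ in each entry. Corresponding tiles and supertiles therefore differ by at most $C^{n+1}\delta_n$, which is summable.

Hence each tile and supertile converges to a limiting position, which does not depend on the witnesses. The limits of each order have disjoint interiors and cover space. They form a tiling, depending covariantly on the hierarchy. By Lemma 6.1 its law is $\mathfrak m$, whatever the invariant law on hierarchies was.

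The letter and position of the $n$-box determine the tiles covering that box to within $\sum_{i\ge n}C^{i+1}\delta_i$. The coloring is continuous almost everywhere. So for large $n$ some function col of these data gives the right color with probability at least $1-\varepsilon/2$, under every invariant law. Apply Theorem 1.2, and let $\mathcal T(\omega)$ be the tiling of $\mathfrak h(\omega)$. Statements 1–3 follow.

If a pure phase were periodic, the average of its finitely many translates would be an equilibrium state. Pure phases have trivial tail, so $\mathcal T$ would take only finitely many values in this state. This is impossible, since $\mathfrak m$ has no atoms. ∎

## 7. Conclusions and Speculations

Finite-range forces can enforce an asymptotically round structure at positive temperature, in the physical dimensions 2 and 3.

We can also say how this substance would be recognized. Color a point 1 if it is within a fixed distance of the center of its tile, and 0 otherwise. The diffraction measure of this coloring is rotation invariant, with no Bragg peak away from the origin. The spectral measures of two functions of $L^2$ norm at most 1 differ, in total variation norm, by at most twice their $L^2$ distance. So the diffraction of the spins of color 1 is within $2\sqrt\varepsilon$ of this isotropic pattern, folded modulo the reciprocal lattice.

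The model has clear limitations. Its set of spins is astronomically large. The scaffold has Bragg peaks of its own, although they are almost invisible in the colors. We also make no claim of stability under general perturbations, since Lemma 5.2 is an exact cancellation. The slow rates of [DSV] lead us to expect that a small field coupled to orientation would break the QQ order into very large grains.

Forces that are invariant under all rigid motions cannot couple to orientation, so for particles in the continuum the cancellation might be automatic. It would be interesting to know whether such forces can produce QQ order with no scaffold, and so with no Bragg peaks at all.
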